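\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}\newcommand{\bbL}{\mathbb L}
\newcommand{\bbM}{\mathbb M}\newcommand{\bbO}{\mathbb O}
\newcommand{\bth}{{\boldsymbol\theta}}
\newcommand{\ve}{{\mathbf e}}\newcommand{\vf}{{\mathbf f}}
\newcommand{\tr}{{\mathsf t}}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\lr}{\leftrightarrow}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\title{The correlation length in every direction for the critical planar random-cluster and Potts models with $q>4$}
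\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, in every direction and for every $q>4$, the rate of exponential decay of the two-point function of the critical random-cluster and Potts models with free boundary conditions. We obtain the following.
\begin{enumerate}
\item On $\bbZ^2$, the rate is the support function of the set $\{\cosh\frac{t_1}2+\cosh\frac{t_2}2\le2\cosh\frac R2\}$, where $R$ is the diagonal rate found by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion.
\item On any doubly periodic isoradial graph, such as the triangular or the hexagonal lattice, the rate is given by an explicit maximization over one real parameter.
\end{enumerate}
The proof uses commuting transfer matrices and the star-triangle transformation to derive a functional equation between the rates of different lattices. The Bethe Ansatz supplies one number per lattice, and the equation determines the rest.
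\end{abstract}

\section{Introduction}

\subsection{Motivation}

Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT} proved that the random-cluster and Potts models on $\bbZ^2$ have a discontinuous phase transition when $q>4$. Their main theorem has three parts: the critical free and wired measures differ, the wired one is ordered, and the free one has an explicit correlation length along the diagonal.

Ray and Spinka \cite{RS} later found a short proof of discontinuity. D'Alimonte \cite{DA} recently made the first two parts exact, by proving Baxter's formulas for the jumps of the edge density and of the magnetization. Less is known about the third part. Duminil-Copin, Li and Manolescu \cite{DLM} showed that the correlation length is finite on all doubly periodic isoradial graphs. Dober, Glazman and Ott \cite{DGO} described the geometry of long interfaces on $\bbZ^2$. Closest to our subject, Manolescu and Mohanarangan \cite{MM} proved that the correlation length becomes isotropic as $q\searrow4$. To our knowledge, the diagonals of $\bbZ^2$ have remained the only directions in which its value is rigorously known.

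This paper computes the correlation length in all directions, on all doubly periodic isoradial graphs. On $\bbZ^2$, the dependence on the direction was derived in the physics literature by Fujimoto \cite{Fuj}, so our contribution in that case is the proof.

\subsection{Results for the Potts model}

Throughout, $q>4$ and $\lambda>0$ satisfies $\cosh\lambda=\sqrt q/2$. For $\theta\in\bbR$, set
\begin{equation}\label{eq:tau}
\tau(\theta):=\sum_{k=0}^\infty\frac{4(-1)^k\sin((2k+1)\theta)}{(2k+1)\sinh\big(\frac{\pi^2(2k+1)}{2\lambda}\big)}
\qquad\text{and}\qquad R:=\tau(\tfrac\pi2).
\end{equation}
We check in Section~\ref{sec:F} that $\tau(\theta)$ is a continuous, odd and strictly increasing function of $\sin\theta$. The constant $R$ is the one computed in \cite{DGHMT}, and $R\sim8\exp(-\pi^2/\sqrt{q-4})$ as $q\searrow4$. For $x\in\bbR^2$, define
\begin{equation}\label{eq:nu}
\nu(x):=\max\big\{t_1x_1+t_2x_2\ :\ \cosh\tfrac{t_1}2+\cosh\tfrac{t_2}2\le2\cosh\tfrac R2\big\}.
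\end{equation}
Let $\mu^0_{\beta_c}$ be the free Gibbs measure of the $q$-state Potts model on $\bbZ^2$, with Hamiltonian $-\sum_{x\sim y}\mathbf 1[\sigma_x=\sigma_y]$, at $\beta_c=\log(1+\sqrt q)$.

\begin{theorem}\label{thm:Potts}
For every integer $q>4$, as $x\to\infty$ in $\bbZ^2$,
\[
-\log\big(\mu^0_{\beta_c}[\sigma_0=\sigma_x]-\tfrac1q\big)=\nu(x)+o(|x|).
\]
\end{theorem}

\subsection{Results for the random-cluster model}

Let $G$ be a finite graph with edge-weights $y_e>0$. The free random-cluster measure $\phi_G$ gives a set $\omega$ of open edges a probability proportional to $q^{k(\omega)}\prod_{e\in\omega}y_e$, where $k(\omega)$ is the number of clusters. For infinite $G$, it is the limit of the free measures on finite subgraphs. We write $u\lr v$ if $u$ and $v$ are in the same cluster. On $\bbZ^2$, the critical weights are $y_e=\sqrt q$.

\begin{theorem}\label{thm:RCM}
Consider the critical random-cluster model on $\bbZ^2$ with $q>4$. As $x\to\infty$,
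\[
-\log\phi_{\bbZ^2}[0\lr x]=\nu(x)+o(|x|).
\]
In particular, the inverse correlation length along the axes is $2\operatorname{arccosh}(2\cosh\frac R2-1)$. Moreover, as $q\searrow4$, uniformly in $\vartheta$,
\begin{equation}\label{eq:aniso}
\nu(\cos\vartheta,\sin\vartheta)=\sqrt2\,R\,\Big(1-\frac{R^2}{96}\cos^2(2\vartheta)+O(R^4)\Big).
\end{equation}
\end{theorem}

The case $\nu(\frac12,\frac12)=R$ is the third part of \cite[Thm.~1.2]{DGHMT}. The convex set in \eqref{eq:nu} is the Wulff shape studied in \cite{MM}, and \eqref{eq:aniso} gives the exact speed at which it becomes round.

Our proof passes through other lattices and yields a more general statement. Identify $\bbR^2$ with $\bbC$. Take an edge-to-edge tiling of the plane by rhombi of side $1$, with vertices coloured alternately black and white, $0$ being a black vertex. The black vertices and the diagonals joining them form an \emph{isoradial graph} $\bbG$. If the rhombus of the edge $e$ has angle $\theta_e$ at its white corners, the critical weight of $e$ is
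\begin{equation}\label{eq:weights}
y_e=\sqrt q\,\frac{A(\theta_e)}{A(\pi-\theta_e)},\qquad\text{where }A(\theta):=\sinh\big(\lambda-\tfrac{\lambda\theta}\pi\big);
\end{equation}
see \cite{DLM}. A \emph{period} is a translation preserving the coloured tiling. We call $\bbG$ \emph{periodic} if it has two independent periods. Examples include the critical square, triangular and hexagonal lattices, isotropic or not.

Let $v$ be a vertex, and let $e^{i\theta_1},\dots,e^{i\theta_n}$ be the steps of a path from $0$ to $v$ along sides of rhombi. For $\chi\in\bbR$, set
\[
\ell_\chi(v):=\sum_{j=1}^n\tau(\theta_j+\chi).
\]
Since $\tau(\theta+\pi)=-\tau(\theta)$, this sum vanishes around every rhombus, so it does not depend on the path.

\begin{theorem}\label{thm:iso}
Let $q>4$ and let $\bbG$ be a periodic isoradial graph. As $v\to\infty$ in $\bbG$,
\[
-\log\phi_\bbG[0\lr v]=\max_{\chi\in\bbR}\ell_\chi(v)+o(|v|).
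\]
\end{theorem}

We have $\tau(\theta)=R\sin\theta+O(R^3)$ as $q\searrow4$, so the maximum is $R|v|(1+O(R^2))$, with a constant depending on $\bbG$. This is a quantitative version, for all periodic graphs, of the universality proved in \cite{MM} for rectangular lattices. A formula of the same type gives the decay of the massive Green function of Boutillier, de Tili\`ere and Raschel \cite{BTR}.

\subsection{Results for the six-vertex model}

For $\theta\in(0,\pi)$, set $u=\lambda\theta/\pi$ and
\[
a=\sinh(\lambda-u),\qquad b=\sinh u,\qquad c=\sinh\lambda,
\]
so that $\Delta=(a^2+b^2-c^2)/(2ab)=-\cosh\lambda$. Consider arrows on the edges of the square grid, with two arrows entering each vertex. A vertex has weight $a$ if its arrows all point right or down, or all point left or up. It has weight $b$ in the two mirror cases, and weight $c$ in the two remaining ones.

For $N\in4\bbN$, let $V_{N,r}(\theta,h)$ be the transfer matrix of a periodic row of $N$ vertices, restricted to states with $N/2+r$ up arrows. The parameter $h\in\bbR$ is a twist: the arrow on one marked horizontal edge has an extra weight $e^h$ if it points right, and $e^{-h}$ otherwise. This matrix is non-negative and irreducible. Let $\Lambda_{N,r}(\theta,h)$ be its Perron--Frobenius eigenvalue.

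\begin{theorem}\label{thm:6V}
For every $\theta\in(0,\pi)$ and every even $r\ge2$,
\[
\lim_{N\to\infty,\ N\in4\bbN}\frac{\Lambda_{N,r}(\theta,0)}{\Lambda_{N,0}(\theta,0)}=e^{-r\tau(\theta)}.
\]
\end{theorem}

The case $\theta=\pi/2$ is contained in \cite[Thm.~1.3]{DGHMT}, and a related expansion for growing $r$ is \cite[Thm.~2]{DKKMT}. The theorem follows quickly from the control of Bethe roots in those papers. We will also use twists $h$ of order $N$, but never need to solve the Bethe equations for them.

\subsection{Organization of the paper}

\paragraph{Section 2: Study of the transfer matrices.} We recall the commutation of the transfer matrices and prove Theorem~\ref{thm:6V}.

\paragraph{Section 3: Proofs of the theorems.} The argument has three steps.
\begin{enumerate}
\item On graphs made of horizontal rows of rhombi, the Legendre transform of the decay rate is a sum of contributions of the rows. Theorem~\ref{thm:6V} gives its value at zero.
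\item The two-point function of a periodic graph along a generic period equals that of a graph made of rows.
\item These two facts yield a functional equation, which we solve using convexity and symmetry.
\end{enumerate}

\paragraph{Section 4: Fourier computations.} We prove the three identities for $\tau$ used in the text.

\paragraph{Notation.} The constants $c_0,C>0$ may change from line to line. Numbered statements of other papers refer to their arXiv versions.

\section{Study of the transfer matrices}

\subsection{Commutation and the Bethe Ansatz}

For fixed $N$, $r$ and $h$, the matrices $V_{N,r}(\theta,h)$ with $\theta\in(0,\pi)$ commute. This is the classical consequence of the Yang--Baxter equation; see \cite[Ch.~9]{Bax} and \cite{Res}. The twist does not affect the argument, because the ice rule makes $\operatorname{diag}(e^h,e^{-h})^{\otimes2}$ commute with the $R$-matrix.

Commuting irreducible non-negative matrices share their positive eigenvector. Hence, if $Z_r(h)$ is the sum of the entries of $\big(\prod_{j=1}^dV_{N,r}(\theta_j,h)\big)^M$, then
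\begin{equation}\label{eq:PF}
\lim_{M\to\infty}\frac1M\log Z_r(h)=\sum_{j=1}^d\log\Lambda_{N,r}(\theta_j,h).
\end{equation}

For $\mu>0$, let $k_\mu$ be the odd function with derivative
\[
k_\mu'(\alpha)=\frac{\sinh\mu}{\cosh\mu-\cos\alpha}=\sum_{m\in\bbZ}e^{-\mu|m|}e^{im\alpha}.
\]
We use the following known result. The roots and their density are studied in \cite[Prop.~2.1, Thms.~2.3 and~2.6]{DGHMT}. The case $a\neq b$ is \cite[Thms.~3--5]{DKKMT}, where the roots are our $\alpha_j/2$. We have reversed all arrows and paired the complex conjugate factors in the eigenvalue.

\begin{theorem}[\cite{DGHMT,DKKMT}]\label{thm:BA}
Fix an even $r\ge0$. For $N\in4\bbN$ large and $n=N/2-r$, there are reals $\alpha_1<\dots<\alpha_n$, with $\alpha_{n+1-j}=-\alpha_j$, having the following properties.
\begin{enumerate}
\item The function $z(\alpha):=\frac1{2\pi}\big(Nk_\lambda(\alpha)-\sum_lk_{2\lambda}(\alpha-\alpha_l)\big)$ satisfies $z(\alpha_j)=j-\frac{n+1}2$.
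\item The measure $\frac1N\sum_j\delta_{\alpha_j}$ converges weakly to $\rho(\alpha)d\alpha$ on $[-\pi,\pi]$, where $\rho$ is continuous, strictly positive, and satisfies $2\pi\rho(\alpha)=k_\lambda'(\alpha)-\int_{-\pi}^\pi k'_{2\lambda}(\alpha-\beta)\rho(\beta)d\beta$.
\item For $\theta<\pi/2$, one has $\Lambda_{N,r}(\theta,0)=a^N\prod_jL_1(\alpha_j)+b^N\prod_jL_2(\alpha_j)$, where
\[
L_1(\alpha)=\Big(\frac{\cosh(\lambda+2u)-\cos\alpha}{\cosh(\lambda-2u)-\cos\alpha}\Big)^{1/2},\qquad
L_2(\alpha)=\Big(\frac{\cosh(3\lambda-2u)-\cos\alpha}{\cosh(\lambda-2u)-\cos\alpha}\Big)^{1/2}.
\]
\end{enumerate}
\end{theorem}

\subsection{From the Bethe roots to the eigenvalues: proof of Theorem~\ref{thm:6V}}

The case $\theta=\pi/2$ is known, and a reflection exchanges $\theta$ and $\pi-\theta$. We therefore assume that $2u<\lambda$. We use the standard device of completing the roots by the holes of the counting function $z$; see for instance \cite{Koz}.

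Fix an even $r\ge0$. We have $|z''|\le CN$, and $z'/N$ tends to $\rho$ uniformly by item~2. Thus $z'\ge c_0N$ for large $N$. Moreover, $z$ is odd and $z(\alpha+2\pi)=z(\alpha)+N-n$, so $z(\pm\pi)=\pm(n/2+r)$, which is an integer. It follows that $z$ takes a value in $\bbZ+\frac12$ at exactly $n+2r$ points of $(-\pi,\pi)$. These are the $n$ roots, and $2r$ points within $O(1/N)$ of $\pm\pi$.

For $m\ge1$, let $S_m=\sum_j\cos(m\alpha_j)$. The second derivative of $y\mapsto\cos(mz^{-1}(y))$ is $O(m^2/N^2)$. The midpoint rule on $n+2r$ unit intervals gives
\[
S_m+2r(-1)^m=\int_{-\pi}^\pi\cos(m\alpha)z'(\alpha)d\alpha+O(m^2/N)=Ne^{-m\lambda}-e^{-2m\lambda}S_m+O(m^2/N),
\]
that is,
\begin{equation}\label{eq:Sm}
S_m=\frac{Ne^{-m\lambda}-2r(-1)^m}{1+e^{-2m\lambda}}+O(m^2/N).
\end{equation}

The ratio $L_2/L_1$ is largest at $\alpha=0$. By concavity of $\log\sinh$,
\[
\frac{L_2}{L_1}\le\frac{\sinh(\lambda-u+\lambda/2)}{\sinh(u+\lambda/2)}\le\frac ab.
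\]
The second term of the eigenvalue is thus at most $(b/a)^{N/2}$ times the first, and is negligible. Finally,
\[
\log L_1(\alpha)=2u+\sum_{m\ge1}\frac{2e^{-m\lambda}\sinh(2mu)}m\cos(m\alpha),
\]
with exponentially decaying coefficients. Summing over the roots and using \eqref{eq:Sm}, we find
\[
\log\Lambda_{N,r}(\theta,0)=Nf-r\Big(2u+2\sum_{m\ge1}\frac{(-1)^m\sinh(2mu)}{m\cosh(m\lambda)}\Big)+o(1),
\]
where $f$ does not depend on $r$. The bracket equals $\tau(\theta)$ by \eqref{eq:series}. \qed

\section{Proofs of the theorems}

\subsection{Random-cluster tools}

We use the FKG inequality, the finite-energy property and the next two standard facts, for which we refer to \cite{Gri}. Let $G'$ be a subgraph of a finite graph $G$, and let $\partial G'$ be the set of its vertices incident to an edge outside $G'$.
\begin{itemize}
\item \emph{Comparison.} Given the edges outside $G'$, the law in $G'$ dominates $\phi_{G'}$, and has density at most $q^{|\partial G'|}$ with respect to it.
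\item \emph{Exploration.} Given the clusters of a fixed set of vertices, the rest of the configuration follows the free measure on the graph with these clusters deleted.
\end{itemize}
In particular, for infinite $G$, the probability $\phi_G[u\lr v]$ is the increasing limit of $\phi_{G'}[u\lr v]$ along any exhaustion by finite subgraphs.

We also need two results on isoradial graphs with the weights \eqref{eq:weights}.
\begin{itemize}
\item \emph{Exponential decay} \cite[Thm.~1.2]{DLM}. Let $\bbG$ be periodic. Then
\[
\delta_\bbG(K):=\max_v\phi_\bbG[v\text{ is connected to a vertex at distance at least $K$ from }v]
\]
decays exponentially in $K$.
\item \emph{Star-triangle invariance} \cite[Sec.~2]{DLM}. Suppose that a finite union of rhombi contains three that form a hexagon, and replace them by the other tiling of this hexagon. Then the probability that two black vertices other than its centre are connected does not change.
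\end{itemize}

Let $\bbG$ be periodic. For a period $x$, the FKG inequality shows that
\[
\nu_\bbG(x):=\lim_{n\to\infty}-\tfrac1n\log\phi_\bbG[0\lr nx]
\]
exists, is subadditive, and satisfies $\phi_\bbG[0\lr x]\le e^{-\nu_\bbG(x)}$. By exponential decay, it extends to a norm on the plane. Approximating all directions by those of finitely many periods, and using FKG and finite energy, one gets as usual
\begin{equation}\label{eq:shape}
-\log\phi_\bbG[0\lr v]=\nu_\bbG(v)+o(|v|).
\end{equation}
Our task is to compute $\nu_\bbG$.

\subsection{From the six-vertex model to layered graphs}

Let $\bth=(\theta_1,\dots,\theta_d)\in(0,\pi)^d$ with $d$ even, and extend it periodically. Let $\gamma=\gamma(\bth)$ be the bi-infinite path with $\gamma_0=0$ and $\gamma_j-\gamma_{j-1}=e^{i\theta_j}$. The points $\gamma_j+m$ with $j,m\in\bbZ$ are the vertices of a tiling whose $j$-th row consists of rhombi with sides $1$ and $e^{i\theta_j}$. We call the corresponding graph $\bbL(\bth)$ \emph{layered}. It has periods $2$ and $x:=\gamma_d$.

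For a single angle $\theta$, write $\nu_\theta(s,t):=\nu_{\bbL(\theta,\theta)}(s+te^{i\theta})$. For $H\in\bbR$, define
\[
\zeta_\bth(H):=\inf_{m\in\bbR}\big[\nu_{\bbL(\bth)}(x+m)-Hm\big]
\qquad\text{and}\qquad
\zeta_\theta(H):=\inf_{m\in\bbR}\big[\nu_\theta(m,1)-Hm\big].
\]
These take values in $[-\infty,\infty)$, and $\zeta_{(\theta,\theta)}=2\zeta_\theta$.

\begin{proposition}\label{prop:add}
For every $\bth$ and $H$, one has $\zeta_\bth(H)=\sum_{j=1}^d\zeta_{\theta_j}(H)$. Moreover, $\zeta_\theta(0)=\tau(\theta)$ for every $\theta\in(0,\pi)$.
\end{proposition}

The proof considers $r$ clusters crossing a cylinder and lets $r$ tend to infinity. This idea, and the exploration in Step~2 below, come from \cite[Sec.~3.3]{DGHMT}. Here we use large $r$ for both bounds, so that no reflection symmetry is needed, and we control the slope of the clusters with the twist.

\begin{proof}
Write $\bbL=\bbL(\bth)$. Let $r\ge2$ be even and $N=4rK$ with $K$ even. Set
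\[
h=\frac{(r-1)NH}{2r},\qquad E_{N,r}(\theta)=\log\frac{\Lambda_{N,0}(\theta,0)}{\Lambda_{N,r}(\theta,h)},\qquad E=\sum_{j=1}^dE_{N,r}(\theta_j).
\]
Let $\bbO$ be the cylinder made of the rows $1,\dots,Md$ of $\bbL$, modulo the translation by $N$. Let $\mathcal N$ be the number of clusters joining its bottom to its top. A curve from bottom to top has \emph{shift} $m$ if its lift to the plane goes from some point $v$ to $v+Mx+m$.

\medskip\noindent\textbf{Step 1: the loop representation.}
We use the correspondence of Baxter, Kelland and Wu \cite{BKW}. In each rhombus, draw two disjoint smooth arcs joining midpoints of adjacent sides and meeting the sides perpendicularly. They go around the white corners if the edge is open, and around the black corners otherwise. The arcs form loops, together with $N$ curves ending on the boundary of $\bbO$.

Close the latter curves around the black boundary vertices, and let $l(\omega)$ be the resulting total number of loops. The graph $\bbO$ is planar, so Euler's formula shows that $l(\omega)-2k(\omega)-|\omega|$ is constant. By \eqref{eq:weights}, $\phi_\bbO(\omega)$ is therefore proportional to
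\[
W(\omega):=\sqrt q^{\,l(\omega)}\prod_{\text{rhombi}}A(\text{angle of the corners that the arcs go around}).
\]

Call a curve from bottom to top a \emph{strand}, and let $2U$ be the number of strands. If $U\ge1$, the strands cut the cylinder into $2U$ regions, which contain alternately one crossing cluster and one crossing dual cluster. If $U=0$, then $\mathcal N\le1$. Since $r\ge2$, the events $U\ge r$ and $\mathcal N\ge r$ coincide.

On this event, choose a strand and let $\mathsf s$ be its shift, so that $|\mathsf s|\le NMd$. Any other curve, and any open path, lifts to a curve lying between two consecutive lifts of this strand. Hence all strands and all open crossings have shift within $N$ of $\mathsf s$.

Now orient all loops and boundary curves. Replace the factor $\sqrt q^{\,l(\omega)}$ by a factor $e^{\lambda\vartheta/2\pi}$ for each arc turning by the signed angle $\vartheta$. Add a factor $e^{h}$ or $e^{-h}$ for each crossing of $\gamma$ to the right or to the left. The orientations define arrows across the sides of the rhombi, which obey the ice rule. Four of the six local arrow configurations come from a single pair of arcs, whose turns cancel; their weights are $A(\theta_j)=a$ or $A(\pi-\theta_j)=b$. The other two come from both pairs of arcs, and have weight $ae^{\pm u}+be^{\mp(\lambda-u)}=c$. Thus $Z_r(h)$ is the total weight of the oriented configurations with $U+r$ strands going up and $U-r$ going down.

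We next sum over the orientations for fixed $\omega$.
\begin{itemize}
\item A contractible loop contributes $e^\lambda+e^{-\lambda}=\sqrt q$.
\item Non-contractible loops exist only if $U=0$, and contribute $2$ each when $h=0$. They all cross $\gamma$, so their number $l_0$ is at most $Md$.
\item A curve ending on the boundary turns by $0$ or $\pm\pi$. If $U\ge1$, its signed number of crossings of $\gamma$ is $\pm\mathsf s/N+O(1)$ for a strand going up or down, and $O(1)$ otherwise.
\end{itemize}
Writing $\asymp$ for equality up to factors bounded uniformly in $M$, we obtain
\[
Z_r(h)\asymp\sum_\omega W(\omega)\mathbf 1_{\mathcal N\ge r}\,e^{(r-1)H\mathsf s}
\qquad\text{and}\qquad
Z_0(0)\asymp\sum_\omega W(\omega)\big(\tfrac2{\sqrt q}\big)^{l_0}.
\]
Let $X_M:=\phi_\bbO[\mathbf 1_{\mathcal N\ge r}\,e^{(r-1)H\mathsf s}]$. Then \eqref{eq:PF} gives
\begin{equation}\label{eq:X}
-E-d\log\tfrac{\sqrt q}2\le\liminf_{M\to\infty}\tfrac1M\log X_M\le\limsup_{M\to\infty}\tfrac1M\log X_M\le-E.
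\end{equation}

\medskip\noindent\textbf{Step 2: lower bound on $E$.}
In this step $C$ may depend on $N$ and $r$, but not on $M$ or $m$. If $\mathcal N\ge r$ and $\mathsf s=m$, there are bottom vertices $v_1,\dots,v_r$ in distinct clusters, each joined to the top by an open path with shift within $N$ of $m$.

Fix $v_1,\dots,v_r$ and explore their clusters in turn. Once a first crossing cluster has been deleted, no cycle of the remaining graph winds around the cylinder. Each of its components therefore lifts to a subgraph of $\bbL$. By exploration and comparison, each of $v_2,\dots,v_r$ has the required connection with conditional probability at most
\[
\sum_{m'\in2\bbZ,\ |m'-m|\le N}\phi_\bbL[0\lr Mx+m']\le Ce^{-\nu_\bbL(Mx+m)}.
\]
Summing over $v_1,\dots,v_r$ and $m$, we get
\[
X_M\le C\sum_{|m|\le NMd}e^{-(r-1)[\nu_\bbL(Mx+m)-Hm]}\le CMe^{-(r-1)M\zeta_\bth(H)}.
\]
Together with \eqref{eq:X}, this yields
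\begin{equation}\label{eq:Elow}
E\ge(r-1)\zeta_\bth(H)-d\log\tfrac{\sqrt q}2.
\end{equation}

\medskip\noindent\textbf{Step 3: upper bound on $E$.}
Fix a rational $m_0$ and $\eta>0$. In this step, constants may depend on $m_0$, $\eta$ and $H$, but not on $r$, $K$ or $M$. Choose an integer $k\ge1$ with $km_0\in2\bbZ$ and a finite subgraph $B\subset\bbL$ such that the period $w=k(x+m_0)$ satisfies
\[
\phi_B[0\lr w]\ge e^{-k(\nu_\bbL(x+m_0)+\eta)}.
\]
Take $M\in k\bbN$, and let $\psi$ be the real linear form with $\psi(1)=1$ and $\psi(w)=0$. For an interval $I$, let $\bbL_I$ be the subgraph of the rows $1,\dots,Md$ induced by the vertices with $\psi\in I$.

Let $T=\bbL_{[-K_0,K_0]}$, with $K_0$ a large constant. It contains all but a bounded number of the translates $B+jw$ with $0\le j<M/k$. We use the FKG inequality along this chain, and finite energy at its two ends, to get
\begin{equation}\label{eq:tube}
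\phi_T[0\lr M(x+m_0)]\ge c_0\,e^{-M(\nu_\bbL(x+m_0)+\eta)}.
\end{equation}

The graph $D=\bbL_{[-2K,N-2K)}$ is obtained from $\bbO$ by deleting at most $CM$ edges. These are all closed with probability at least $e^{-CM}$, and the conditional law is then $\phi_D$. For large $K$, the graph $D$ contains the $r$ disjoint tubes $T+4jK$ with $0\le j<r$.

We separate the tubes as follows. Let $C_1$ bound the variation of $\psi$ along an edge. Let $\mathcal A$ be the event that, for each $0\le j\le r-2$, no vertex with $|\psi-(4j+2)K|\le C_1$ is connected to a vertex with $|\psi-(4j+2)K|\ge K$. By FKG and comparison, for large $K$,
\[
\phi_D[\mathcal A]\ge\big(1-\delta_\bbL(c_0K)\big)^{CrM}.
\]
For large $K$, the event $\mathcal A$ does not depend on the edges of the tubes, and it prevents different tubes from being connected. Given $\mathcal A$, the law in the tubes dominates the product of their free measures. If each tube contains the translate of the crossing in \eqref{eq:tube}, then $\mathcal N\ge r$ and $|\mathsf s-Mm_0|\le N$. Therefore
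\[
\limsup_{M\to\infty}\tfrac1M\log X_M\ge-C+Cr\log\big(1-\delta_\bbL(c_0K)\big)-r\big(\nu_\bbL(x+m_0)+\eta\big)+(r-1)Hm_0.
\]
By \eqref{eq:X},
\begin{equation}\label{eq:Eup}
\limsup_{K\to\infty}E\le C+r\big(\nu_\bbL(x+m_0)-Hm_0+\eta\big).
\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
Divide \eqref{eq:Elow} and \eqref{eq:Eup} by $r$, let $r\to\infty$, and then optimize over $m_0$ and $\eta$. This gives
\[
\zeta_\bth(H)=\lim_{r\to\infty}\liminf_{K\to\infty}\frac1r\sum_{j=1}^dE_{N,r}(\theta_j)=\lim_{r\to\infty}\limsup_{K\to\infty}\frac1r\sum_{j=1}^dE_{N,r}(\theta_j).
\]
The same identity for $(\theta_j,\theta_j)$ shows that both limits of the $j$-th term equal $\zeta_{\theta_j}(H)$. This proves the first claim. When $H=0$ we have $h=0$, and Theorem~\ref{thm:6V} gives the second.
\end{proof}

\subsection{From layered graphs to periodic graphs}

Baxter's principle of $Z$-invariance \cite{Bax78} predicts that a two-point function depends only on the steps of a path between the two points. We prove the case we need by star-triangle transformations, in the spirit of \cite{GM,DLM}. There is a specific difficulty when $q>4$: rhombi pushed far away act as boundary conditions, and could select the wired phase. Most of the work is to exclude this.

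\subsubsection{Tracks and staircases}

A \emph{track} is a bi-infinite chain of rhombi glued along parallel sides. We identify it with the curve through the midpoints of these sides. Each track separates the plane in two, and two tracks cross at most once \cite{KS}. In a periodic tiling, every track is invariant under a non-zero period, which defines its direction. There are finitely many such directions. There are at least two, since two crossing tracks with a common period would cross infinitely often. We call a period \emph{generic} if it is parallel to no track.

We say that $\bth$ is \emph{admissible} for $\bbG$ if $\gamma(\bth)$ runs along sides of rhombi of $\bbG$ and $x=\gamma_d$ is a generic period of $\bbG$. The next two lemmas are versions of well-known facts on rhombic tilings and on sweeping arrangements of curves (compare \cite{BMS,SH}). We include their proofs.

\begin{lemma}\label{lem:path}
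Let $x$ be a generic period of $\bbG$. After rotating $\bbG$ and $x$ about $0$, there is an admissible $\bth$ with $\gamma_d=x$.
\end{lemma}

\begin{proof}
Take a shortest path from $0$ to $x$ along sides of rhombi. Its length is even. It suffices to show that its steps lie in an open half-plane.

The path crosses no track $\tr$ twice. Otherwise, some piece of it crosses $\tr$ twice and has both endpoints on the same border of $\tr$. The route along this border crosses distinct tracks, once each. All of them separate the two endpoints, so they are also crossed by the piece. The route along the border is thus strictly shorter, a contradiction.

Orient each track $\tr$ along a period $w_\tr$ with $\det(w_\tr,x)>0$. Let $\ve_\tr$ be the unit vector along its parallel sides, pointing from its right to its left. The track $\tr+x$ cannot cross $\tr$, since their sides are parallel, so it lies to the left of $\tr$. The left side of $\tr$ is therefore stable under adding $x$. Hence a track separating $0$ from $x$ has $0$ on its right, and each step of our path is one of the $\ve_\tr$.

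Let $\mathcal T$ be the set of tracks for which $w_\tr$ has the most clockwise direction. If $\tr\in\mathcal T$ and $\tr'\notin\mathcal T$, then $\tr'$ crosses $\tr$ from right to left. In their common rhombus $\tr'$ moves in direction $\ve_\tr$, so $\det(\ve_\tr,\ve_{\tr'})>0$. Fixing $\tr'$, we see that the $\ve_\tr$ with $\tr\in\mathcal T$ lie in an open half-plane. Let $\ve$ be the most clockwise of them. Then the vectors of all tracks have argument in $[\arg\ve,\arg\ve+\pi)$. There are finitely many of these vectors, so they lie in an open half-plane.
\end{proof}

Fix an admissible $\bth$. A \emph{staircase} is a bi-infinite path along sides of rhombi of $\bbG$, invariant under $x$, whose steps have positive imaginary part. It crosses every track, since $x$ is generic. It does so only once, since two successive crossings would use opposite steps.

\begin{lemma}\label{lem:sweep}
Let $\gamma'\ne\gamma''$ be staircases, with $\gamma''$ weakly to the right of $\gamma'$. Then some rhombus between them has two consecutive sides on $\gamma'$.
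\end{lemma}

\begin{proof}
Number the sides of $\gamma'$ in order. Let $\tr_i$ be the track through side $i$, let $\lozenge_i$ be the rhombus to the right of this side, and let $\tr_{f(i)}$ be the other track through $\lozenge_i$. Among the $i$ for which $\lozenge_i$ lies between $\gamma'$ and $\gamma''$, choose one minimizing $|f(i)-i|$, and set $j=f(i)$. Since $\tr_j$ crosses $\gamma''$ only once, $\lozenge_j$ also lies between the staircases.

The pieces of $\tr_i$ and $\tr_j$ from $\gamma'$ to the centre of $\lozenge_i$, together with a piece of $\gamma'$, enclose a bounded domain. Suppose that $\lozenge_j\ne\lozenge_i$. Then $\tr_{f(j)}$ enters this domain at the centre of $\lozenge_j$. It cannot cross $\tr_j$ again. Nor can it cross the piece of $\tr_i$, which is contained in $\lozenge_i$. It must leave through $\gamma'$, so $f(j)$ is strictly between $i$ and $j$. This contradicts minimality. Hence $\lozenge_j=\lozenge_i$, and $i,j$ are adjacent sides of this rhombus.
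\end{proof}

Moving $\gamma'$ across such a rhombus and all its translates by $\bbZ x$ gives a new staircase. We call this a \emph{flip}. Modulo $x$, there are finitely many rhombi between $\gamma'$ and $\gamma''$, so finitely many flips lead from one to the other.

\subsubsection{Invariance of the two-point function}

\begin{proposition}\label{prop:Z}
If $\bth$ is admissible for $\bbG$, then $\phi_\bbG[0\lr v]=\phi_{\bbL(\bth)}[0\lr v]$ for every $v\in\bbZ x$.
\end{proposition}

\begin{proof}
Write $\bbL=\bbL(\bth)$. Choose a period $y$ of $\bbG$ such that $\gamma+y$ is strictly to the right of $\gamma$. Let $\sA$ be the part of the tiling of $\bbL$ between $\gamma$ and $\gamma+2$. Let $\sB$ be the part of the tiling of $\bbG$ between $\gamma$ and $\gamma+y$. Translates of these two \emph{slabs} can be glued side by side in any order, with matching colours. Using only $\sA$ gives $\bbL$, and using only $\sB$ gives $\bbG$. Alternating them gives a third periodic graph $\bbM$. We show that both probabilities in the statement equal $\phi_\bbM[0\lr v]$.

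\medskip\noindent\textbf{Step 1: slabs commute.}
Given a staircase $\gamma'$ between $\gamma$ and $\gamma+y$, cut $\sB$ along $\gamma'$ and translate the right part by $1$. Fill the gap with a column of rhombi having horizontal sides. Flipping $\gamma'$ across a rhombus $\lozenge$ changes this tiling exactly by retiling the hexagons $\lozenge+[0,1]+jx$ with $j\in\bbZ$. By Lemma~\ref{lem:sweep}, finitely many such operations carry the column from the left of $\sB$ to its right. The slab $\sA$ consists of two columns, so we can transform $\sA\sB$ into $\sB\sA$.

Consider a strip made of finitely many slabs on each side of $\gamma$, and apply one such operation within two adjacent slabs on the same side. The hexagons have disjoint interiors, and their centres are not on $\gamma$. Exhaust the strip by finite unions of rhombi that contain, for each hexagon, all or none of its rhombi. Star-triangle invariance then shows that the probability of $0\lr v$ is unchanged.

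Consequently, all strips with $k$ slabs of each type on each side of $\gamma$ give the same probability $g_k(v)$ to this event. Ordering the slabs alternately, we see that
\begin{equation}\label{eq:gk}
g_k(v)\nearrow\phi_\bbM[0\lr v]\qquad\text{as }k\to\infty.
\end{equation}

Now let $S$ be the strip in which the $2k$ slabs $\sA$ are in the middle, and let $S'\subset\bbL$ be their union. Set $\beta_k=\phi_S[0\lr\partial S']$. We claim that
\begin{equation}\label{eq:sandwich}
\phi_{S'}[0\lr v]\le g_k(v)\le\phi_\bbL[0\lr v]+\beta_k.
\end{equation}
The first inequality is comparison. For the second, work in a finite subgraph of $S$ and explore the clusters of $\partial S'$. If they avoid $0$, the component of $0$ in the remaining graph is a subgraph of $\bbL$ carrying its free measure. The claim follows by exhausting $S$.

\medskip\noindent\textbf{Step 2: $\beta_k$ tends to $0$.}
Fix $\eta>0$. By exponential decay on $\bbM$, there is an integer $L$, independent of $k$, with
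\[
\sum_{j\ge1}\phi_\bbM[0\lr jLx]\le\eta.
\]
Let $v_j=jLx$ for $1\le j\le J$. Call $v_j$ \emph{good} if it is connected to $\partial S'$, but to no $v_i$ with $i<j$. The measure $\phi_S$ is invariant under $x$. By \eqref{eq:gk}, each $v_j$ is thus good with probability at least $\beta_k-\eta$.

For large $k$, the distance from $\gamma$ to $\partial S'$ is at least $c_0k$. Let $F$ be the finite subgraph of $S'$ induced by the vertices with imaginary part in $[-c_0k-2,\ \Im v_J+c_0k+2]$. Its boundary in $S$ has at most $2dLJ+C_k$ vertices, where $C_k$ does not depend on $J$. In the restriction of the configuration to $F$, the good vertices lie in distinct clusters, and each is connected to distance $c_0k$.

By exploration and comparison, $m$ given vertices have this property with $\phi_F$-probability at most $\delta_\bbL(c_0k)^m$. The bound on the density with respect to $\phi_F$ gives
\[
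\phi_S[\text{at least $\eta J$ of the $v_j$ are good}]\le q^{2dLJ+C_k}\,2^J\,\delta_\bbL(c_0k)^{\eta J}.
\]
For every large enough $k$, this tends to $0$ as $J\to\infty$. The expected proportion of good vertices is then at most $\eta+o(1)$, and hence $\beta_k\le2\eta$.

Letting $k\to\infty$ in \eqref{eq:sandwich}, we obtain $\phi_\bbM[0\lr v]=\phi_\bbL[0\lr v]$. The same argument with the slabs $\sB$ in the middle gives $\phi_\bbM[0\lr v]=\phi_\bbG[0\lr v]$.
\end{proof}

The function $m\mapsto\nu_{\bbL(\bth)}(x+m)$ is convex and finite. By Legendre duality, its value at $0$ is $\sup_H\zeta_\bth(H)$. Propositions~\ref{prop:add} and~\ref{prop:Z} therefore show that, for admissible $\bth$,
\begin{equation}\label{eq:master}
\nu_\bbG(x)=\sup_{H\in\bbR}\sum_{j=1}^d\zeta_{\theta_j}(H).
\end{equation}

\subsection{The functional equation and its solution}

So far we know $\zeta_\theta$ only at $H=0$. We determine it everywhere by applying \eqref{eq:master} to tilings by translates of a single rhombus.

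For non-parallel unit vectors $\ve,\ve'$, let $\nu_{\ve,\ve'}$ be the norm of the graph whose tiling has sides $\ve$ and $\ve'$. Since the weights depend only on angles, these norms are covariant under rotations and reflections. For $\ve=e^{i\theta}$, write $\tau[\ve]=\tau(\theta)$, and set
\[
\Gamma_{\ve,\ve'}(s,t):=\nu_{\ve,\ve'}(s\ve+t\ve')-s\,\tau[\ve]-t\,\tau[\ve'].
\]
This function is positively homogeneous, and $\Gamma_{\ve,\ve'}(s,t)=\Gamma_{\ve',\ve}(t,s)=\Gamma_{-\ve,\ve'}(-s,t)$.

\begin{lemma}\label{lem:FE}
Let $\ve,\ve',\vf$ be unit vectors, with $\ve\neq\ve'$ strictly on the same side of the line $\bbR\vf$. For all $s,t\ge0$,
\begin{equation}\label{eq:FE}
\Gamma_{\ve,\ve'}(s,t)=\min_{m\in\bbR}\big[\Gamma_{\ve,\vf}(s,m)+\Gamma_{\ve',\vf}(t,-m)\big].
\end{equation}
\end{lemma}

\begin{proof}
The terms involving $\tau$ are the same on both sides, so it suffices to prove the identity for the norms. After a rotation, $\vf=1$, $\ve=e^{i\theta}$ and $\ve'=e^{i\theta'}$ with $\theta,\theta'\in(0,\pi)$. By homogeneity and continuity, we may take $s$ and $t$ to be positive even integers. The sequence made of $s$ copies of $\theta$ and $t$ copies of $\theta'$ is admissible for the tiling with sides $\ve,\ve'$. By \eqref{eq:master} and Fenchel's duality theorem for finite convex functions,
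\[
\nu_{\ve,\ve'}(s\ve+t\ve')=\sup_H\big[s\zeta_\theta(H)+t\zeta_{\theta'}(H)\big]=\min_m\big[\nu_\theta(m,s)+\nu_{\theta'}(-m,t)\big].\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:tight}
For all non-parallel unit vectors $\ve,\ve'$, the function $\Gamma_{\ve,\ve'}$ is non-negative on $\bbR^2$ and vanishes at some non-zero point.
\end{proposition}

\begin{proof}
\textbf{Step 1: one horizontal vector.} Let $\Im\ve>0$. Since $\tau[1]=0$, the identity $\zeta_\theta(0)=\tau(\theta)$ says that $\min_m\Gamma_{\ve,1}(1,m)=0$. Also, $\Gamma_{\ve,1}(s,m)\ge0$ trivially when $s\le0$. Thus $\Gamma_{\ve,1}\ge0$ everywhere. Taking $\vf=1$ in \eqref{eq:FE}, we deduce that
\begin{equation}\label{eq:quadrant}
\Gamma_{\ve,\ve'}(s,t)\ge0\qquad\text{whenever }\Im\ve,\Im\ve'>0\text{ and }s,t\ge0.
\end{equation}

We next locate the zeros of $\Gamma_{\ve,1}$. Suppose that $\Re\ve>0$ and $m\ge0$. Rotating $\ve$ to $i$ and using \eqref{eq:quadrant}, we get
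\[
\nu_{\ve,1}(\ve+m)=\nu_{i,i\bar\ve}(i+m\,i\bar\ve)\ge\tau[i]+m\,\tau[i\bar\ve]>\tau[\ve].
\]
The minimum of $\Gamma_{\ve,1}(1,\cdot)$ is therefore attained at a negative point. The reflection $z\mapsto-\bar z$ preserves $\tau[\cdot]$ and treats the case $\Re\ve<0$. In summary, there is $\kappa(\ve)>0$ with
\begin{equation}\label{eq:drift}
\Gamma_{\ve,1}(1,-\kappa(\ve))=0\ \text{ if }\Re\ve>0,
\qquad
\Gamma_{\ve,1}(1,\kappa(\ve))=0\ \text{ if }\Re\ve<0.
\end{equation}

\medskip\noindent\textbf{Step 2: reduction.} We must show that the minimum of $\Gamma_{\ve,\ve'}$ on the unit circle is $0$. This minimum varies continuously when $\ve$ and $\ve'$ are rotated together, since only the terms in $\tau$ change. We may thus assume that neither vector is horizontal or vertical. By changing signs, exchanging the vectors and reflecting, we may also assume that
\[
0<\Im\ve'\le\Im\ve\qquad\text{and}\qquad\Re\ve'>0.
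\]
Then $\ve$ and $-1$ are both strictly to the left of $\bbR\ve'$. Apply Lemma~\ref{lem:FE} to this pair, with $\vf=\ve'$. For all $s,p\ge0$, it gives
\begin{equation}\label{eq:FE2}
\Gamma_{\ve,1}(s,-p)=\min_{t\in\bbR}\big[\Gamma_{\ve,\ve'}(s,-t)+\Gamma_{\ve',1}(t,-p)\big].
\end{equation}

\medskip\noindent\textbf{Step 3: non-negativity.} Let $s,t\ge0$. We have $\Gamma_{\ve,\ve'}(s,t)\ge0$ by \eqref{eq:quadrant}, and $\Gamma_{\ve,\ve'}(-s,-t)\ge0$ trivially. Take $p=t\kappa(\ve')$ in \eqref{eq:FE2}. The left-hand side is non-negative, and $\Gamma_{\ve',1}(t,-p)=0$ by \eqref{eq:drift}. Hence $\Gamma_{\ve,\ve'}(s,-t)\ge0$. Finally, the reflection exchanging $\ve$ and $\ve'$ preserves $\nu_{\ve,\ve'}$, so
\[
\Gamma_{\ve,\ve'}(-s,t)=\Gamma_{\ve,\ve'}(t,-s)+(s+t)\big(\tau[\ve]-\tau[\ve']\big)\ge0.
\]

\medskip\noindent\textbf{Step 4: existence of a zero.} If $\Re\ve>0$, take $(s,p)=(1,\kappa(\ve))$ in \eqref{eq:FE2}. The left-hand side vanishes and both terms on the right are non-negative. Hence $\Gamma_{\ve,\ve'}(1,-t)=0$ for some $t$.

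If $\Re\ve<0$, use \eqref{eq:FE} with $\vf=1$ and $(s,t)=(\kappa(\ve'),\kappa(\ve))$. By \eqref{eq:drift}, both terms on the right vanish at $m=\kappa(\ve)\kappa(\ve')$. Hence $\Gamma_{\ve,\ve'}(s,t)=0$.
\end{proof}

For $\theta\in(0,\pi)$, consider the dual unit ball
\[
\mathcal W_\theta:=\{(X,Y)\in\bbR^2:\ sX+tY\le\nu_\theta(s,t)\text{ for all }s,t\}.
\]
Proposition~\ref{prop:tight}, applied to $e^{i\chi}$ and $e^{i(\chi+\theta)}$, says that $(\tau(\chi),\tau(\chi+\theta))\in\partial\mathcal W_\theta$ for every $\chi$. These points form a connected set which is symmetric about the origin, so they meet every ray from the origin. Therefore
\begin{equation}\label{eq:W}
\partial\mathcal W_\theta=\big\{(\tau(\chi),\tau(\chi+\theta)):\chi\in\bbR\big\}.
\end{equation}

\subsection{From the functional equation to the random-cluster model: proof of Theorems~\ref{thm:iso} and~\ref{thm:RCM}}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
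Since $\nu_\theta$ is the support function of $\mathcal W_\theta$, Legendre duality gives
\[
\zeta_\theta(H)=\sup\{Y:(H,Y)\in\mathcal W_\theta\}.
\]
By \eqref{eq:W}, this is $-\infty$ if $|H|>R$. Otherwise, write $H=\tau(\chi)$ with $|\chi|\le\pi/2$. The boundary points with abscissa $H$ have parameters $\chi$ and $\pi-\chi$. We have $\sin(\chi+\theta)-\sin(\pi-\chi+\theta)=2\cos\chi\sin\theta\ge0$, and therefore
\[
\zeta_\theta(\tau(\chi))=\tau(\chi+\theta)\ge\tau(\pi-\chi+\theta).
\]
Inserting this in \eqref{eq:master}, we find that for admissible $\bth$,
\[
\nu_\bbG(x)=\max_{|\chi|\le\pi/2}\sum_{j=1}^d\tau(\theta_j+\chi)=\max_{\chi\in\bbR}\ell_\chi(x).
\]
The first and last expressions are invariant under rotations. By Lemma~\ref{lem:path}, they agree for every generic period.

Each $\ell_\chi$ is additive on periods, so it agrees there with a linear form on the plane. These forms are bounded uniformly in $\chi$, and their maximum is continuous and positively homogeneous. The directions of generic periods are dense, so this maximum equals $\nu_\bbG$ everywhere. Every vertex is at bounded distance from a period, hence $\max_\chi\ell_\chi(v)=\nu_\bbG(v)+O(1)$. The theorem follows from \eqref{eq:shape}.
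\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RCM}]
The map $(x_1,x_2)\mapsto(x_1-x_2)+i(x_1+x_2)$ identifies the critical model on $\bbZ^2$ with the one on $\bbL(\frac\pi2,\frac\pi2)$. The decay rate on $\bbZ^2$ is thus the support function of the image of $\mathcal W_{\pi/2}$ under $(X,Y)\mapsto(t_1,t_2)=(Y+X,Y-X)$. By \eqref{eq:W} and \eqref{eq:curve}, the boundary points of this image satisfy
\[
\cosh\tfrac{t_1}2+\cosh\tfrac{t_2}2=2\cosh\tfrac X2\cosh\tfrac Y2=2\cosh\tfrac R2.
\]
Each ray from the origin contains exactly one solution of this equation. The image is therefore the convex set in \eqref{eq:nu}, which proves the first claim. The largest value of $t_1$ in this set is attained at $t_2=0$, which gives the rate along the axes.

As $R\to0$, the equation of the boundary reads $|t|^2=2R^2+\frac1{48}(2R^4-t_1^4-t_2^4)+O(R^6)$. Its radius in direction $\vartheta$ is then
\[
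\varrho(\vartheta)=\sqrt2R\big(1-\tfrac{R^2}{96}\cos^2(2\vartheta)+O(R^4)\big).
\]
The support function is $\max_\varepsilon\varrho(\vartheta+\varepsilon)\cos\varepsilon$. Since $\max_\varepsilon(CR^2|\varepsilon|-c_0\varepsilon^2)=O(R^4)$, it equals $\varrho(\vartheta)(1+O(R^4))$. This is \eqref{eq:aniso}.
\end{proof}

\subsection{From the random-cluster to the Potts model: proof of Theorem~\ref{thm:Potts}}

The Edwards--Sokal coupling (see \cite{Gri}) gives
\[
\mu^0_{\beta_c}[\sigma_0=\sigma_x]-\tfrac1q=\big(1-\tfrac1q\big)\,\phi_{\bbZ^2}[0\lr x],
\]
so the result follows from Theorem~\ref{thm:RCM}. \qed

\section{Fourier computations}\label{sec:F}

The identities below belong to the classical theory of elliptic functions. We give direct proofs.

\paragraph{A product formula.} Let $Q=e^{-\pi^2/(2\lambda)}$. In \eqref{eq:tau}, write
\[
\frac1{\sinh(\pi^2m/2\lambda)}=2\sum_{j\ge1}Q^{(2j-1)m}
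\qquad\text{and}\qquad
(-1)^k\sin((2k+1)\theta)=\cos\big((2k+1)(\theta-\tfrac\pi2)\big).
\]
Summing over $m=2k+1$ first, we obtain
\begin{equation}\label{eq:product}
\tau(\theta)=2\sum_{j\ge1}\log\frac{1+2Q^{2j-1}\sin\theta+Q^{4j-2}}{1-2Q^{2j-1}\sin\theta+Q^{4j-2}}.
\end{equation}
This is a continuous, odd and strictly increasing function of $\sin\theta$.

\paragraph{The series from the Bethe Ansatz.} For $0<\theta<\pi/2$ and $u=\lambda\theta/\pi$, we claim that
\begin{equation}\label{eq:series}
2u+2\sum_{m\ge1}\frac{(-1)^m\sinh(2mu)}{m\cosh(m\lambda)}=\tau(\theta).
\end{equation}
We adapt the contour argument used for $\theta=\pi/2$ in \cite[Sec.~4]{DGHMT}. Integrate
\[
\frac{\pi\sinh(2uz)}{z\cosh(\lambda z)\sin(\pi z)}
\]
around the rectangle $|\Re z|\le J+\frac12$, $|\Im z|\le\pi J/\lambda$, with $J\in\bbN$. On the contour, the integrand is $O(e^{-\pi|\Im z|}/J)$, so the integral tends to $0$. The residues at the integers add up to the left-hand side of \eqref{eq:series}. The residue at each of the two poles $\pm i\pi(2k+1)/(2\lambda)$ is $-\frac12$ times the $k$-th term of \eqref{eq:tau}. The claim follows.

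\paragraph{The equation of the curve.} For every $\theta$,
\begin{equation}\label{eq:curve}
\cosh\tfrac{\tau(\theta)}2\,\cosh\tfrac{\tau(\theta+\pi/2)}2=\cosh\tfrac R2.
\end{equation}
To see this, define on $\bbC\setminus\{0\}$ the meromorphic functions
\[
P(z)=\prod_{j\ge1}\frac{(1+Q^{2j-1}z)(1+Q^{2j-1}/z)}{(1-Q^{2j-1}z)(1-Q^{2j-1}/z)}
\qquad\text{and}\qquad
\Psi(z)=P(z)+P(-z).
\]
One checks that $P(-z)=1/P(z)$, $P(1/z)=P(z)$ and $P(Q^2z)=-P(z)$. By \eqref{eq:product},
\[
\Psi(e^{i(\theta-\pi/2)})=2\cosh\tfrac{\tau(\theta)}2.
\]
The poles of $\Psi$ are simple and located at $\pm Q^{2j+1}$ with $j\in\bbZ$. Moreover,
\[
\Psi(iQ)=-\Psi(i/Q)=-\Psi(-iQ)=-\Psi(iQ),
\]
so $\Psi$ vanishes at all the points $\pm iQ^{2j+1}$. Hence $\Psi(z)\Psi(iz)$ is holomorphic on $\bbC\setminus\{0\}$. It is invariant under $z\mapsto Q^2z$, thus bounded, thus constant. Its value at $z=1$ is $4\cosh(R/2)$, which proves \eqref{eq:curve}.

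\end{document}
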